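\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amscd}
\usepackage[a4paper,text={150mm,230mm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bU}{\mathbb U}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
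\newcommand{\db}{\bar\partial}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hyperbolicity without polarization]{Hyperbolicity of canonical rings and isotriviality for unpolarized K\"ahler families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth families of compact K\"ahler manifolds with no polarization. We prove that two fibers over points at Kobayashi pseudo distance zero have isomorphic canonical rings. When the pseudo distance of the base vanishes identically and the fibers have semi-ample canonical bundle, we prove a Torelli theorem: the Kodaira--Spencer map has the same kernel as the differential of the period map of holomorphic $2$-forms. This extends the isotriviality theorem of Deng for canonically polarized and polarized Calabi--Yau manifolds. The special case of projective fibers is the strong form of a conjecture of Deng.
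\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main theorems}
By a \emph{family of K\"ahler manifolds} we mean a proper holomorphic submersion $f:X\to Y$ onto a connected complex manifold whose fibers $X_y$ are connected and K\"ahler. No relation between the K\"ahler classes of different fibers is assumed. The base is \emph{$H$-special} if its Kobayashi pseudo distance $d_Y$ is zero \cite{Cam04}.

Deng \cite{Den19} proved that families of canonically polarized or polarized Calabi--Yau manifolds over an $H$-special base are isotrivial. Without a polarization this fails, as the twistor family of a K3 surface over $\bP^1$ shows. In that example the Hodge structures do not form a polarized variation and $f_*K_{X/Y}$ is negative, so the usual tools fail too. Our first result is that the canonical ring
\[
R(X_y)=\bigoplus_{m\geq0}R_m(X_y),\qquad R_m(X_y)=H^0(X_y,K_{X_y}^m),
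\]
still cannot move, whatever the fibers are.

\begin{main}\label{main:ring}
Let $f:X\to Y$ be a family of K\"ahler manifolds. If $d_Y(p,q)=0$, then $R(X_p)\simeq R(X_q)$ as graded $\bC$-algebras. In particular, over an $H$-special base all fibers have the same canonical ring.
\end{main}

The theorem is false for non-K\"ahler fibers, even over an elliptic curve (Example \ref{ex}). We prove it for all $p,q$ at which the plurigenera $P_m=\dim R_m$ take their generic values. This is no restriction, by the invariance of plurigenera in the recent preprint of Hu--Liu \cite{HL26}. That preprint is used for nothing else. It is not needed when $f$ is projective or the fibers have semi-ample canonical bundle, and the next three theorems are independent of it.

Theorem \ref{main:ring} comes from a uniform estimate. The space $R_m(X_y)$ carries the pseudonorm $\Phi_y(s)=\int_{X_y}|s|^{2/m}$. In Definition \ref{def:delta} we introduce a distance $\delta$ on the linear isometry classes of such spaces.

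\begin{main}\label{main:Lip}
Let $f:X\to Y$ be a family of K\"ahler manifolds of dimension $n$. Let $m\geq2$, and let $N$ be the generic value of $P_m(X_y)$. There is a constant $C$ depending only on $n,m,N$ such that
\[
\delta(\Phi_p,\Phi_q)\leq C\,d_Y(p,q)
\]
whenever $P_m(X_p)=P_m(X_q)=N$.
\end{main}

For semi-ample canonical bundles we can say what does move. Let $\kappa:T_yY\to H^1(X_y,T_{X_y})$ be the Kodaira--Spencer map. Let $\mathcal P$ be the local period map $y\mapsto H^{2,0}(X_y)\subset H^2(X_y,\bC)$.

\begin{main}\label{main:Torelli}
Let $f:X\to Y$ be a family of K\"ahler manifolds with semi-ample canonical bundle over an $H$-special base. Then $\ker\kappa=\ker d\mathcal P$ at every point of $Y$.
\end{main}

Thus the number of moduli of such a family is the rank of $\mathcal P$. The case of rank zero gives an isotriviality criterion.

\begin{main}\label{main:iso}
A family as in Theorem \ref{main:Torelli} is a holomorphic fiber bundle if and only if $\mathcal P$ is locally constant. This happens in each of the following cases:
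\begin{enumerate}
\item $R^2f_*\bR$ has a section which is a K\"ahler class on every fiber;
\item every fiber is projective.
\end{enumerate}
\end{main}

Case (2) contains Deng's theorem. It also gives the biholomorphic conclusion in \cite[Conjecture 1.4]{Den19}, without the assumptions that $f$ is projective and $Y$ is quasi-projective.

\subsection{Related results}
Brody hyperbolicity of moduli of canonically polarized manifolds is due to Viehweg--Zuo \cite{VZ03}. Kobayashi hyperbolicity of effectively parametrized bases is due to To--Yeung \cite{TY15}; see also \cite{Sch12}. Deng \cite{Den22} proved pseudo Kobayashi hyperbolicity for bases of maximally varying projective families with semi-ample canonical bundle. For projective families over bases that are special in Campana's algebraic sense, Taji \cite{Taj20} proved birational isotriviality when the fibers have good minimal models. Li--Liu \cite{LL24} pass from birational isotriviality to isotriviality for projective families of good minimal manifolds. All these results use a polarization.

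We begin, as Viehweg and Zuo do, with the cyclic cover defined by a pluricanonical form $s$, but we let $s$ vary in the whole space $R_m(X_y)$. In these directions the cohomology of the cover is polarizable, and we show that $s^{1/m}$ generates an irreducible local system. By Schur's lemma this piece is then polarized in the directions of $Y$ as well, after rescaling by a function on $Y$. The twistor directions only affect that function, and isometry classes of pseudonorms are unchanged by rescaling.

Several other ideas are borrowed. Combining the iterated Kodaira--Spencer maps in a Schwarz lemma goes back to \cite{Sch12,TY15,Den22}. Recovering a variety from its pseudonorms is the program of Chi--Yau \cite{CY08}, and Rudin's theorem was applied to such questions in \cite{Mar03,DWZZ20}. Lemma \ref{lem:inj} is a K\"ahler analogue of Kawamata's Torelli theorem for cyclic covers \cite{Kaw85}.

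Theorems \ref{main:Torelli} and \ref{main:iso} fail for non-minimal fibers: blow up a fixed K3 surface at a point moving on an elliptic curve. We have not proved their bimeromorphic counterpart.

\begin{question}
Let $f$ be a family of non-uniruled K\"ahler manifolds over an $H$-special base, with $\mathcal P$ locally constant. Are all fibers bimeromorphic?
\end{question}

\subsection*{Conventions}
The unit disk is $\bD$. A Zariski open set is the complement of a closed analytic subset. \emph{VHS} stands for complex variation of Hodge structures, not necessarily polarized. Its flat connection is $\nabla$ and its Higgs field is $\theta$. We identify $\mathrm{Gr}_F$ with the underlying smooth bundle through the Hodge decomposition.

\section{Preliminary}
\subsection{Plurigenera and pseudonorms}\label{sec:pluri}
In a family of K\"ahler manifolds, $P_m(X_y)$ is independent of $y$ by \cite[Corollary 1.2]{HL26}; see \cite{LPWZ26} for K\"ahler total spaces. For projective morphisms this is Siu's theorem \cite{Siu02}.

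For semi-ample canonical bundles it follows from Levine's theorem \cite{Lev83}: if a general member of $|kK_{X_y}|$ is smooth, then $P_k$ is constant near $y$. Indeed, take $k\geq m$ with $|kK_{X_y}|$ free. A section with smooth divisor extends to nearby fibers and defines a smooth family of cyclic covers of degree $k$. The space $R_m$ is an eigenspace in $H^{n,0}$ of the cover, so its dimension is locally constant.

Fix $m\geq2$. A \emph{pseudonorm} on $\bC^N$ is a continuous subadditive function $\Phi$, positive outside $0$, with $\Phi(\lambda s)=|\lambda|^{2/m}\Phi(s)$. Choose a basis in $\{\Phi=1\}$ whose determinant has maximal modulus. By Cramer's rule and subadditivity, the corresponding coordinates satisfy
\begin{equation}\label{eq:adapted}
\max_i|s_i|^{2/m}\leq\Phi(s)\leq\sum_i|s_i|^{2/m}.
\end{equation}
We call them \emph{adapted}.

\begin{definition}\label{def:delta}
Let $\mu_\Phi$ be the probability measure on $\bC^N$ with density proportional to $e^{-\Phi}$. For a Borel function $\chi:(\bC^N)^k\to[-1,1]$ invariant under the diagonal action of $\GL_N(\bC)$, put $I_\chi(\Phi)=\int\chi\,d\mu_\Phi^{\otimes k}$. Define
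\[
\delta(\Phi,\Phi')=\sup_{k,\chi}\frac1k\,|I_\chi(\Phi)-I_\chi(\Phi')|.
\]
\end{definition}

This depends only on the isometry classes and satisfies the triangle inequality. The next proof is modeled on Gromov's reconstruction theorem for metric measure spaces \cite{Gro99}.

\begin{lemma}\label{lem:delta}
If $\delta(\Phi,\Phi')=0$, then $\Phi'=\Phi\circ G$ for some $G\in\GL_N(\bC)$.
\end{lemma}
\begin{proof}
Take a sequence of independent random vectors with law $\mu_\Phi$, and write it in the basis formed by its first $N$ terms. By the law of large numbers, the empirical measures of the resulting sequence converge almost surely to a linear image of $\mu_\Phi$. By hypothesis, the same construction for $\Phi'$ gives a sequence with the same law. So $\mu_{\Phi'}=\mu_{\Phi\circ G}$ for some $G$. Then $\Phi'-\Phi\circ G$ is constant, and it vanishes at $0$.
\end{proof}

\subsection{Variations of Hodge structures}
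We use two standard facts about a polarized VHS.
\begin{itemize}
\item[(H1)] On a disk with coordinate $t$, write $\theta=\theta_{\partial_t}$. A nowhere zero holomorphic section $x$ of $\mathrm{Gr}^p_F$ satisfies
\[
\partial_t\db_t\log|x|^2\geq(|\theta^*x|^2-|\theta x|^2)/|x|^2 .
\]
This is Griffiths' curvature formula \cite[Chapter 13]{CMP17}.
\item[(H2)] On a quasi-projective manifold, the Hodge components of a flat section are flat, and the VHS is an orthogonal sum of sub-VHS with irreducible monodromy. See \cite[Theorem 7.22]{Sch73} and \cite[1.11--1.13]{Del87}.
\end{itemize}

\begin{lemma}\label{lem:const}
On an $H$-special manifold $Y$, a VHS with an integral structure and a flat real polarization has zero Higgs field.
\end{lemma}
\begin{proof}
The monodromy group $\Gamma$ is discrete, so it acts properly by isometries on the period domain $\mathcal D$. Thus $\Gamma\backslash\mathcal D$ is a metric space. The horizontal holomorphic sectional curvature of $\mathcal D$ has a negative upper bound \cite[Theorem 13.6.3]{CMP17}. By the Ahlfors--Schwarz lemma, $Y\to\Gamma\backslash\mathcal D$ is Lipschitz for $d_Y$. It is therefore constant.
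\end{proof}

\begin{lemma}\label{lem:der}
Let $F$ be a compact K\"ahler manifold of pure dimension $n$. Let $\cN\subset H^2(F,\bQ)$ be a sub-Hodge structure whose real span contains a K\"ahler class $\omega$. Let $\fs$ be the space of degree preserving derivations of the ring $H^*(F,\bQ)$ that kill $\cN$. Then $\fs$ is a Hodge structure of weight $0$, polarized by $-\tr(ab)$. If $a\in\fs^{-1,1}$ commutes with $\bar a$, then $a=0$.
\end{lemma}
\begin{proof}
The space $\fs$ is the kernel of a morphism of Hodge structures. An element of $\fs$ kills $H^0$ and $\omega$, hence $H^{2n}$. So it is skew for the Poincar\'e pairing and commutes with $\omega$. It therefore preserves the Lefschetz decomposition and is skew for the Hodge--Riemann forms. Hence the adjoint of $a\in\fs^{p,-p}$ for the Hodge metric is $(-1)^{p+1}\bar a$. This gives the polarization. In the last assertion, $a$ is both normal and nilpotent.
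\end{proof}

\section{A Schwarz lemma without polarization}\label{sec:Schwarz}
In this section $m\geq2$, and $f:X\to S$ is a family of K\"ahler manifolds of dimension $n$. We assume that $S=\bD$ or that $P_m$ is constant. Then $E=f_*K_{X/S}^m$ is a vector bundle, and $E_y\subset R_m(X_y)$ with equality for general $y$. We assume that its rank $N$ is positive. The pseudonorms define a continuous function $\Phi$ on the total space of $E$.

\subsection{Cyclic covers}
Consider the space
\[
\{(\tau,s)\in K_{X/S}\times_SE:\ \tau^m=s(x),\text{ where }x\in X\text{ is the base point of }\tau\},
\]
on which $\lambda\in\bC^*$ acts by $(\lambda\tau,\lambda^ms)$. Let $Z$ be its canonical resolution \cite{Wlo09}. It is $\bC^*$-equivariant, and it is an isomorphism over the smooth locus. Let $\pi:Z\to X$ be the projection.

By generic smoothness and Thom's isotopy lemma \cite[Part I, \S1]{GM88}, applied to the projectivization of $E$, there are dense Zariski open sets $S^\circ\subset S$ and $E^\circ\subset E$ with the following properties.
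\begin{itemize}
\item $E^\circ$ is $\bC^*$-invariant, misses the zero section, and is a topological fiber bundle over $S^\circ$. For $y\in S^\circ$ we have $E_y=R_m(X_y)$.
\item $Z\to E$ is smooth over $E^\circ$. For $s\in E^\circ$, the set $\{\tau\neq0\}$ is dense in the fiber $Z_s$.
\end{itemize}

The cohomology of the $Z_s$ is a VHS on $E^\circ$. It need not be polarizable, but \emph{its restriction to each quasi-projective manifold $E^\circ_y$ is}. Indeed, $X_y$ is K\"ahler, and finite maps and blow-ups are projective. So over the unit ball of $E_y$ there is a closed $(1,1)$-form which is K\"ahler on each smooth $Z_s$. The action of $\bR_{>0}$ extends its class to a flat family of K\"ahler classes on $E_y^\circ$.

Let $e=s^{1/m}$ be the holomorphic $n$-form on $Z_s$ defined by $\tau$. The $m$-th roots of unity act on $H^n(Z_s,\bC)$; let $V$ be the eigenspace containing $e$. It is a VHS on $E^\circ$ with a flat Hermitian form
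\[
Q(\alpha,\beta)=\frac{i^{n^2}}m\int_{Z_s}\alpha\wedge\bar\beta,\qquad Q(e,e)=\Phi .
\]
The Hodge decomposition is $Q$-orthogonal. Since $\bigwedge^kT_{X_y}=\Omega^{n-k}_{X_y}\otimes K_{X_y}^{-1}$, pull-back followed by multiplication by $\tau$ gives maps
\[
j:H^k(X_y,\textstyle\bigwedge^kT_{X_y})\longrightarrow H^k(Z_s,\Omega^{n-k}_{Z_s}),\qquad j(1)=e.
\]
If $\tilde v$ is a tangent vector of $E^\circ$ lying over $v\in T_yS$, then
\begin{equation}\label{eq:VZ}
\theta_{\tilde v}^k\,e=\pm j(\kappa(v)^k).
\end{equation}
This is the comparison used by Viehweg--Zuo \cite{VZ03}. To see it, note that the maps $\pi^*(\Omega_X^p\otimes K_{X/S}^{-1})\to\Omega^p_Z$ respect the filtrations by the number of differentials coming from the bases. So they commute with the connecting homomorphisms, which are the products with the Kodaira--Spencer classes. We write $\theta_v^ke$ for \eqref{eq:VZ}.

\begin{lemma}\label{lem:Hess}
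For $s\in E_y^\circ$, the map $\sigma\mapsto\nabla_\sigma e$ is an isomorphism $E_y\to F^nV$. The Hermitian metric $g_s(\sigma)=Q(\nabla_\sigma e,\nabla_\sigma e)$ satisfies
\begin{equation}\label{eq:Holder}
\Phi(\sigma)^m\leq m^2\,g_s(\sigma)\,\Phi(s)^{m-1}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:VZ} we have $\nabla_\sigma e\in F^nV$. Differentiating under the integral sign in the sense of distributions gives, for almost all small $z$,
\[
g_{s+z\sigma}(\sigma)=\partial_z\db_z\Phi(s+z\sigma)=\frac1{m^2}\int_{X_y}|\sigma|^2|s+z\sigma|^{2/m-2}.
\]
H\"older's inequality and continuity give \eqref{eq:Holder}, hence injectivity.

An element of $F^nV$ has the form $\phi e$, with $\phi$ holomorphic on $\{s\neq0\}\subset X_y$ and $\int|\phi|^2|s|^{2/m}<\infty$. Then $\phi s$ is square integrable, so it extends to an element of $R_m(X_y)$. Thus $F^nV$ has rank at most $N$.
\end{proof}

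\subsection{The polarized factor}
Let $W_y$ be the smallest flat subbundle of $V|_{E_y^\circ}$ containing $e$. It contains $F^nV$ by Lemma \ref{lem:Hess}. It consists of primitive classes for every flat family of K\"ahler classes on $E^\circ_y$, because $e$ is primitive.

\begin{lemma}\label{lem:irr}
$W_y$ is a sub-VHS with irreducible monodromy, polarized by $Q$.
\end{lemma}
\begin{proof}
Decompose $V|_{E^\circ_y}$ as in (H2), and let $\varpi$ be the projection to one summand. It suffices to show that $\varpi e$ is $0$ or $e$.

By Lemma \ref{lem:Hess}, $\varpi e=\nabla_{P(s)}e$ for a holomorphic map $P:E_y^\circ\to E_y$. Since $g_s(P(s))\leq\Phi(s)$, inequality \eqref{eq:Holder} gives $|P(s)|\leq C|s|$. By the theorems of Riemann and Liouville, $P$ is linear. For small $z$ we get $e(\exp(zP)s)=\exp(z\varpi)e(s)$, and so
\begin{equation}\label{eq:flow}
\Phi(\exp(zP)s)=c_0(s)+c_1(s)\exp(2\operatorname{Re}z)
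\end{equation}
for some constants $c_0(s),c_1(s)$. The curve $\exp(zP)s$ leaves $E_y^\circ$ only for a discrete set of $z$. By real analyticity and continuity, \eqref{eq:flow} holds for all $z\in\bC$, and then for all $s\in E_y$.

In particular the group $\exp(i\bR P)$ is bounded, so $P$ is diagonalizable. Applying \eqref{eq:flow} to eigenvectors shows that the eigenvalues lie in $\{0,m\}$. Suppose both occur, with eigenvectors $s_0$ and $s_1$. Then $\Phi(s_0+\lambda s_1)=c_0+c_1|\lambda|^{2/m}$. Letting $\lambda\to0$ and $\lambda\to\infty$ identifies the constants, and we find
\[
\Phi(s_0\pm s_1)=\Phi(s_0)+\Phi(s_1).
\]
For $m\geq2$, the inequalities $|a\pm b|^{2/m}\leq|a|^{2/m}+|b|^{2/m}$ are both equalities only if $ab=0$. So $s_0s_1=0$ on the connected manifold $X_y$, which is absurd. Hence $P=0$ or $P=m$. Since $e$ is homogeneous of degree $1/m$, this means $\varpi e=0$ or $\varpi e=e$.
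\end{proof}

Let $W=\bigcup_yW_y$, and let $\pr:V\to W$ be the $Q$-orthogonal projection. It preserves Hodge types and is flat along each $E_y^\circ$.

\begin{lemma}\label{lem:factor}
Each point of $S^\circ$ has a neighborhood $U$ with the following property. On $E^\circ|_U$ there are a polarized VHS $(\bW,Q_\bW)$ and a holomorphic bundle isomorphism $\iota:\bW\to W$. On each $E^\circ_y$, the map $\iota$ is an isomorphism of VHS and $\iota^*Q$ is a positive constant multiple of $Q_\bW$. The section $w=\iota^{-1}e$ satisfies
\begin{equation}\label{eq:factor}
\iota^{-1}\pr\nabla_{\tilde v}e\in\nabla_{\tilde v}w+\bC w,\qquad
\iota^{-1}\pr\theta^k_ve=\theta^k_{\tilde v}w .
\end{equation}
\end{lemma}
\begin{proof}
Take a small ball $U$ centered at $y_0$. Then $\pi_1(E^\circ|_U)=\pi_1(E^\circ_y)$ for all $y\in U$. So $(W_{y_0},Q)$ extends to an irreducible local system $\bW$ with a flat form $Q_\bW$, and $V$ is semisimple over $U$.

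For each $y$, the section $e$ lies in a single isotypic component of $V$ by Lemma \ref{lem:irr}. By continuity this is always the component $\bW\otimes M$ of type $\bW$, where $M$ is a vector space. By irreducibility, $W_y$ is the product of $\bW$ with a line in $M$. Since $e$ is holomorphic, after shrinking $U$ we can write
\[
e=w\otimes\zeta(y),\qquad W_y=\bW\otimes\zeta(y),
\]
with $w$ and $\zeta:U\to M\setminus0$ holomorphic. Put $\iota(x)=x\otimes\zeta$. By Schur's lemma,
\[
\iota^*Q=c(y)\,Q_\bW,\qquad \iota^{-1}\pr(x\otimes\zeta')=\ell_y(\zeta')\,x,
\]
where $\ell_y$ is a linear form on $M$ with $\ell_y(\zeta(y))=1$. The real function $c$ does not vanish, so it is positive.

The projection $\pr$ is smooth and preserves types. Hence $W\cap F^pV$ has constant rank, and $F^p\bW:=\iota^{-1}(F^pV)$ is a holomorphic subbundle. For a local section $x$ of $F^p\bW$ we have
\[
\iota^{-1}\pr\nabla(x\otimes\zeta)=\nabla x+\ell_y(d\zeta)\,x,
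\]
and the left side takes values in $F^{p-1}\bW$. This proves Griffiths transversality and the first formula in \eqref{eq:factor}. Along a curve tangent to $\tilde v$, the Leibniz rule shows that $\iota^{-1}\pr\nabla^ke-\nabla^kw$ is a combination of the $\nabla^iw$ with $i<k$. These lie in $F^{n-k+1}\bW$, which proves the second formula.
\end{proof}

\subsection{The maximum principle}
Now let $S=\bD$ and $\theta=\theta_{\partial_t}$. Define $\bC^*$-invariant smooth functions on $E^\circ$ by
\[
q_k=(-1)^k\,\frac{Q(\pr\theta^ke,\pr\theta^ke)}{\Phi}=\frac{|\theta^kw|^2}{|w|^2}.
\]
Thus $q_0=1$ and $q_{n+1}=0$. The next lemma uses the smoothness of $f$ over all of $\bD$.

\begin{lemma}\label{lem:bounded}
The functions $q_k$ and $Q(\theta e,\theta e)/\Phi$ are bounded on the part of $E^\circ$ lying over any compact subset of $\bD$.
\end{lemma}
\begin{proof}
Near any point of $\bD$ there is a smooth family of K\"ahler forms $\omega_t$ on $X_t$ \cite{KS60}. A smooth lift of $\partial_t$ gives a smooth family of Dolbeault representatives $\eta_t$ of $\kappa(\partial_t)$.

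Fix $s\in E_t^\circ$. Let $\Omega$ be a K\"ahler form on $Z_s$ whose class belongs to a flat family of K\"ahler classes on $E_t^\circ$. Put $\Omega_\varepsilon=\pi^*\omega_t+\varepsilon\Omega$, and let $\|\cdot\|_\varepsilon$ be its Hodge norm, scaled so that $\|e\|_\varepsilon^2=\Phi$. Since $W_t$ is primitive, $\pr$ is orthogonal for this norm. Hence
\[
q_k\Phi\leq\|\theta^ke\|_\varepsilon^2,\qquad |Q(\theta e,\theta e)|\leq\|\theta e\|^2_\varepsilon .
\]
By \eqref{eq:VZ}, $\pm\theta^ke$ is represented by the $\db$-closed form $\tau\cdot\pi^*\eta_t^k$. Harmonic forms minimize the $L^2$ norm in their Dolbeault class, and $\Omega_\varepsilon\geq\pi^*\omega_t$. Therefore
\[
\|\theta^ke\|^2_\varepsilon\leq C\int_{Z_s}\pi^*\Big(\frac{|s|^{2/m}}{\omega_t^n}\Big)\,\Omega_\varepsilon^n,
\]
where $C$ depends only on $n$, $m$ and $\sup|\eta_t|_{\omega_t}$. As $\varepsilon\to0$, the integral tends to $m\Phi(s)$.
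\end{proof}

\begin{theorem}\label{thm:Schwarz}
On $E^\circ$ one has $\displaystyle q_1\leq\frac{n(n+1)}{2(1-|t|^2)^2}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:Hess}, through any point of $E^\circ$ there is a germ of holomorphic section $s(t)$ along which $\nabla_te=\theta e$ at that point. Let $L$ denote $\partial_t\db_t$ along this germ, evaluated at the point. By \eqref{eq:factor},
\[
L\log\Phi=Q(\theta e,\theta e)/\Phi,\qquad L\log|w|^2=-q_1 .
\]
We have $|\theta^*\theta^kw|\,|\theta^{k-1}w|\geq|\theta^kw|^2$. So where $q_k>0$, (H1) gives
\begin{equation}\label{eq:Toda}
L\log q_k\geq q_1+\frac{q_k}{q_{k-1}}-\frac{q_{k+1}}{q_k}\qquad(1\leq k\leq n).
\end{equation}

The manifold $E\simeq\bD\times\bC^N$ is Stein, and $E\setminus E^\circ$ is $\bC^*$-invariant. So there is a holomorphic function $\Delta\not\equiv0$ vanishing on $E\setminus E^\circ$ and homogeneous of some degree $d$ in $s$. Fix $r<1$. Over $|t|\leq r$, the $\bC^*$-invariant function $\beta=\log|\Delta|^2-md\log\Phi$ is bounded above. By Lemma \ref{lem:bounded}, it satisfies $L\beta\geq-2C$ where $\Delta\neq0$, for some $C>0$.

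Put $h=r^2/(r^2-|t|^2)^2$, so that $h\geq1$ and $L\log h=2h$. Put $b_1=n(n+1)/2$, and $b_k=n(n+1)-k(k-1)$ for $2\leq k\leq n+1$. For $\varepsilon>0$ and $1\leq k\leq n$, consider
\[
x_k=\frac1k\log\frac{q_k}{b_1\cdots b_k}-\log h+\varepsilon\beta
\quad\text{on }\{|t|<r,\ s\neq0,\ \Delta\neq0\}/\bC^* .
\]
By Lemma \ref{lem:bounded}, these functions tend to $-\infty$ at the boundary. We may assume $q_1\not\equiv0$. Then $\max_kx_k$ attains a finite maximum, at some point and for some index $k$.

At that point define $\Lambda>0$ by $q_k=b_1\cdots b_k\Lambda^k$. Then $q_i\leq b_1\cdots b_i\Lambda^i$ for $0\leq i\leq n+1$. The right side of \eqref{eq:Toda} is therefore at least $(2b_1-b_2)\Lambda=2\Lambda$ if $k=1$, and at least $(b_k-b_{k+1})\Lambda=2k\Lambda$ if $k\geq2$. Thus
\[
0\geq Lx_k\geq2\Lambda-2h-2\varepsilon C,
\]
and so $\Lambda/h\leq1+\varepsilon C$. It follows that $x_1\leq\log(1+\varepsilon C)+\varepsilon\sup\beta$ everywhere. Let $\varepsilon\to0$ and then $r\to1$. This proves the bound where $\Delta\neq0$, and continuity gives the rest.
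\end{proof}

\section{Hyperbolicity of canonical rings}
We first turn Theorem \ref{thm:Schwarz} into an estimate for pseudonorms. The main point is that the vector field transporting $\Phi$ is close to a linear one.

\begin{proof}[Proof of Theorem \ref{main:Lip}]
We may assume $N\geq1$. In Steps 1--3 the base is $\bD$. We use the notation of \S\ref{sec:Schwarz} and a holomorphic trivialization $E=\bD\times\bC^N$.

\smallskip
\emph{Step 1: integrability.} By Lemma \ref{lem:Hess} there is a unique vertical $(1,0)$-vector field $\xi$ on $E^\circ$ with $\nabla_te=\nabla_\xi e+\theta e$. It satisfies $\xi(t,\lambda s)=\lambda\xi(t,s)$, and
\[
\partial_t\Phi=\xi\Phi,\qquad \partial_t\db_t\Phi=g(\xi)+Q(\theta e,\theta e).
\]
Let $t$ range over a relatively compact subdisk, and $s$ over a bounded set. By Lemma \ref{lem:bounded} there is a constant $C'$ such that, for almost all $s$, the function $\Phi(t,s)+C'|t|^2$ is subharmonic in $t$ outside a discrete set. Being continuous, it is subharmonic.

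These functions are uniformly bounded. So their Laplacians are locally bounded in mass, and their gradients are locally bounded in $L^2$. By Fubini's theorem, $g(\xi)\in L^1_{\rm loc}(E)$, and the weak derivative $\partial_t\Phi$ lies in $L^2_{\rm loc}(E)$. By \eqref{eq:Holder}, $\xi(t,\cdot)\in L^2_{\rm loc}(\bC^N)$ for almost all $t$.

\smallskip
\emph{Step 2: linear approximation.} Fix such a $t\in S^\circ$. Make a constant linear change of coordinates so that they are adapted to $\Phi_t$. From now on, constants $C$ depend only on $n,m,N$. Let $\bB\subset\bC^N$ be the unit ball. By \eqref{eq:adapted} and \eqref{eq:Holder},
\begin{equation}\label{eq:glower}
g_s(\sigma)\geq C^{-1}|s|^{2/m-2}|\sigma|^2 .
\end{equation}
Write $e_i=\nabla_{\partial/\partial s_i}e$. Let $\theta_k:F^nV\to W_t^{n-1,1}$ be the Higgs field in the direction $\partial/\partial s_k$. Differentiating $g_{i\bar j}=Q(e_i,e_j)$ shows that $\psi=-\log\det(g_{i\bar j})$ satisfies
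\[
\partial_k\db_k\psi=\|\theta_k\|^2\qquad\text{(Hilbert--Schmidt norm)}.
\]
The same holds in every direction, so $\psi$ is plurisubharmonic on $E_t^\circ$. By \eqref{eq:glower} it is locally bounded above, so it extends to $\bC^N$. Moreover
\[
\psi(\lambda s)=\psi(s)+N(2-2/m)\log|\lambda|.
\]
This determines the spherical means of $\psi$ up to a constant, and hence its Riesz mass on $\bB$. We obtain $\int_\bB\sum_k\|\theta_k\|^2\leq C$.

Apply $\db_k$ to the identity $Q(\nabla_te-\sum\xi^ie_i,e_j)=0$. This gives
\[
\sum_i(\db_k\xi^i)\,g_{i\bar j}=Q(\theta e,\theta_ke_j)=Q(\pr\theta e,\theta_ke_j),
\]
and so $g(\db_k\xi)\leq q_1\Phi\,\|\theta_k\|^2$. By \eqref{eq:glower} and Theorem \ref{thm:Schwarz},
\[
\|\db\xi\|_{L^2(\bB\cap E_t^\circ)}\leq\frac C{1-|t|^2}.
\]
Since $\xi\in L^2$, its distributional $\db$ has no extra term on the analytic set $\bB\setminus E_t^\circ$ \cite[Lemma VIII.7.3]{Dem}. Let $A$ be the Bergman projection of $\xi$ on $\bB$. It commutes with the rotations $s\mapsto\lambda s$, $|\lambda|=1$, so it is a linear vector field. H\"ormander's estimate on the ball gives $\|\xi-A\|_{L^2(\bB)}\leq C/(1-|t|^2)$.

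The function $\Phi_t$ is plurisubharmonic and bounded by $C$ on $2\bB$. So its gradient is bounded by $C$ in $L^2(\bB)$. The function $\partial_t\Phi-A\Phi=(\xi-A)\Phi$ is homogeneous of degree $2/m$. The Cauchy--Schwarz inequality and \eqref{eq:adapted} now yield
\begin{equation}\label{eq:L1}
\int_{\bC^N}|\partial_t\Phi-A\Phi|\,d\mu\leq\frac C{1-|t|^2},\qquad\mu=\mu_{\Phi_t}.
\end{equation}

\smallskip
\emph{Step 3: the estimate on a disk.} Let $\chi$ be a function of $k$ vectors $\sigma_1,\dots,\sigma_k$ as in Definition \ref{def:delta}. By Step 1 and homogeneity, the continuous function $I_\chi(\Phi_t)$ has the weak derivative
\[
\partial_tI_\chi(\Phi_t)=-\sum_{i=1}^k\int\chi\cdot\Big(\partial_t\Phi(\sigma_i)-\int\partial_t\Phi\,d\mu\Big)\,d\mu^{\otimes k}.
\]
If we replace $\partial_t\Phi$ by $A\Phi$, the right side becomes $\partial_z|_{z=0}\,I_\chi(\Phi_t\circ\exp(zA))$. This is zero because $\chi$ is invariant. So \eqref{eq:L1} gives $|\partial_tI_\chi(\Phi_t)|\leq Ck/(1-|t|^2)$ almost everywhere. Hence
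\begin{equation}\label{eq:disk}
\delta(\Phi_a,\Phi_b)\leq C\,d_\bD(a,b)\qquad(a,b\in\bD),
\end{equation}
where the pseudonorms are taken on $E_a$ and $E_b$.

\smallskip
\emph{Step 4: chains.} Let $Y$ be arbitrary, and take a chain of disks from $p$ to $q$. At an arbitrarily small cost in length, we can move its intermediate vertices into the dense open set $\{P_m=N\}$. Indeed, by Royden's extension theorem \cite{Roy74}, the graph of each disk, restricted to a slightly smaller disk $\bD_r$, extends to an open embedding of $\bD_r\times(\text{ball})$ in $\bD\times Y$. Composing with affine maps close to $t\mapsto(t,0)$ moves the two marked points independently to any nearby points of $Y$.

Now pull $f$ back to each disk. The bundle $E$ has rank $N$, and its fiber at each marked point is the whole space $R_m$. Summing the inequalities \eqref{eq:disk} proves the theorem.
\end{proof}

Next we recover the ring from the pseudonorms. No compatibility between the isometries in different degrees is required.

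\begin{proposition}\label{prop:ring}
Let $F,F'$ be connected compact K\"ahler manifolds. If $R_m(F)$ and $R_m(F')$ are linearly isometric for every $m\geq2$, then $R(F)\simeq R(F')$.
\end{proposition}
\begin{proof}
The rings $R=R(F)$ and $R'=R(F')$ are finitely generated \cite{Fuj15}. We may assume $R\neq\bC$. The greatest common divisor $b$ of the degrees that occur is the same for both rings. The ring of homogeneous fractions of $R$ is $\mathsf K[u^{\pm1}]$, where $\mathsf K$ is a finitely generated field and $\deg u=b$. Let $B$ be a projective manifold with function field $\mathsf K$. Let $\nu$ be the image of the measure $|u|^{2/b}$ under $F\dashrightarrow B$. Primes denote the same objects for $F'$.

\smallskip
\emph{A local system attached to $\nu$.} Take a smooth model of a finite cover of $F$ on which $u^{1/b}$ is single valued and the map to $B$ is holomorphic. Over a dense Zariski open set $B^\circ$, this map is smooth and $u^{1/b}$ is holomorphic. Locally on $B^\circ$ write $u^{1/b}=\alpha\wedge dz$, with $\alpha$ a relative top form. The density of $\nu$ is then a Hermitian form in the periods of $\alpha$. So locally $\nu=\sum_{i=1}^r\pm|\alpha_i|^2$, with linearly independent holomorphic top forms $\alpha_i$ on $B^\circ$.

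The span of the $\alpha_i$ is determined by $\nu$, as one sees by treating $z$ and $\bar z$ as independent variables. These spans form a local system $\bU$ of rank $r\geq1$. The monodromies of $\det\bU$ and $\det\bU'$ generate a finitely generated subgroup $G\subset\bC^*$.

\smallskip
\emph{An isomorphism of fraction rings.} Let $m=b\ell$, with $\ell$ a large prime, and let $T:R_m\to R'_m$ be an isometry. Let $\sigma_1,\dots,\sigma_N$ be a basis of $R_m$. The ratios $\sigma_i/\sigma_1$ generate $\mathsf K$, and similarly for $F'$.

Rudin's theorem \cite[Theorem I]{Rud76} says the following for finite measures $\mu,\mu'$ and $0<a<2$. If $f_i\in L^a(\mu)$, $f_i'\in L^a(\mu')$ and
\[
\int\Big|1+\sum z_if_i\Big|^a\,d\mu=\int\Big|1+\sum z_if'_i\Big|^a\,d\mu'\qquad\text{for all }z_i\in\bC,
\]
then the maps $(f_i)$ and $(f'_i)$ have the same image measure. Apply it to $f_i=\sigma_i/\sigma_1$, $\mu=|\sigma_1|^{2/m}$ and their counterparts under $T$, with $a=2/m$. The Zariski closure of the support of the image measure is a model of both $\mathsf K$ and $\mathsf K'$. So $T$ extends to a graded isomorphism $\mathsf K[u^{\pm\ell}]\to\mathsf K'[u'^{\pm\ell}]$. Write $T(u^\ell)=\phi\,u'^\ell$. Under the resulting birational identification of $B$ with $B'$, the equality of measures reads $\nu=|\phi|^{2/m}\nu'$.

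Hence $\bU=\phi^{1/m}\,\bU'$ on a Zariski open set. If $\gamma$ is the monodromy character of $\phi^{1/m}$, then $\gamma^r$ takes values in $G$. The character $\gamma^b$ has order $1$ or $\ell$. For large $\ell$, the prime $\ell$ divides neither $r$ nor the order of the torsion subgroup of $G$, so $\gamma^b=1$. Thus $\phi^{1/\ell}\in\mathsf K'$. Setting $Tu=\phi^{1/\ell}u'$ extends $T$ to a graded isomorphism $\mathsf K[u^{\pm1}]\to\mathsf K'[u'^{\pm1}]$, and $|Tu|^{2/b}$ has image $\nu$.

\smallskip
\emph{It preserves holomorphic forms.} Use fixed smooth volume forms to regard densities as functions. Let $s$ be one of finitely many homogeneous generators of $R$, of degree $d$. There is a finite set of nonzero homogeneous elements $a\in R$, independent of $m$, such that $s^ka\in R_m$ for one of them and some $k$. Fix $c>0$ such that all $|a|^{-2c}$ are integrable. Put $\Psi=(\sum|\sigma_i|^2)^{1/m}$. Then $|s|^{2m/d}\leq C|s|^{2k}\leq C'\Psi^m|a|^{-2}$, and so
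\[
\int_F\big(|s|^{2/d}/\Psi\big)^{cm}\,\Psi<\infty .
\]
This is the integral of a function on $B$ against $\nu$. It therefore equals the corresponding integral on $F'$, formed with $Ts$ and the $T\sigma_i$. The function $\sum|T\sigma_i|^2$ is bounded. So once $cm\geq d$, the meromorphic form $Ts$ is square integrable, hence holomorphic. For large $\ell$ we get $TR\subset R'$, and by symmetry $T^{-1}R'\subset R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:ring}]
By \S\ref{sec:pluri}, all plurigenera take their generic values at $p$ and $q$. By Theorem \ref{main:Lip} and Lemma \ref{lem:delta}, $R_m(X_p)$ and $R_m(X_q)$ are isometric for all $m\geq2$. Proposition \ref{prop:ring} concludes the proof.
\end{proof}

\begin{example}\label{ex}
We use the construction of non-K\"ahler manifolds by pulling back twistor families, which goes back to Blanchard and Atiyah. Let $\mathcal T\to\bP^1$ be the twistor family of a K3 surface. Its relative canonical bundle is the pull-back of $\mathcal O(-2)$. Let $Y$ be an elliptic curve, $\wp:Y\to\bP^1$ a double cover, and $a:C\to Y$ a double cover of genus at least $6$.

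Pull $\mathcal T$ back by $(c,y)\mapsto\wp(a(c)+y)$, and project to $Y$. We obtain a proper submersion $X\to Y$ with
\[
R(X_y)=\bigoplus_mH^0\big(C,m(K_C-2L_y)\big),
\]
where $L_y$ is the pull-back of $\mathcal O(1)$, of degree $4$. The bundle $K_C-2L_y$ is ample, so the ring determines it up to the finite group $\mathrm{Aut}(C)$. The map $y\mapsto2L_y$ has finite fibers. So infinitely many canonical rings occur, although $d_Y\equiv0$.
\end{example}

\section{A Torelli theorem over $H$-special bases}
We begin with a statement about a single fiber.

\begin{lemma}\label{lem:inj}
Let $(F,\omega)$ be a compact K\"ahler manifold of dimension $n$, with $|mK_F|$ free and $m\geq2$. Let $s\in R_m(F)$ have smooth, possibly empty, divisor $D$. Let $Z_s$ be the associated cyclic cover.
\begin{enumerate}
\item If $\eta\in H^1(F,T_F)$ satisfies $j(\eta)=0$, and $\eta\lrcorner\,\omega=0$ in $H^2(F,\mathcal O_F)$, then $\eta=0$.
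\item The map $H^{0,1}(F)\to H^{n,1}(Z_s)$, $x\mapsto\pi^*x\wedge e$, has rank $h^0(F,T_F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The eigensheaf of $\pi_*\Omega^p_{Z_s}$ for the character of $e$ is $\mathcal E^p=\Omega^p_F(\log D)\otimes K_F^{-1}$ \cite[Lemma 3.16]{EV92}. Put $\mathcal R^p=\Omega_D^{p-1}\otimes K_F^{-1}$. The residue sequences
\[
0\to\Omega_F^p\otimes K_F^{-1}\to\mathcal E^p\to\mathcal R^p\to0\qquad(p=n-1,\,n)
\]
and the product with $\omega$ give a diagram with exact rows, commutative up to sign:
\[
\begin{CD}
H^0(T_F)@>>>H^0(\mathcal E^{n-1})@>>>H^0(\mathcal R^{n-1})@>>>H^1(T_F)\\
@VVV @VV{\alpha}V @VV{\beta}V @VVV\\
H^1(\mathcal O_F)@>>>H^1(\mathcal E^n)@>>>H^1(\mathcal R^n)@>>>H^2(\mathcal O_F).
\end{CD}
\]
The class of $\pi^*\omega$ is K\"ahler because $\pi$ is finite. So $\alpha$ is bijective, by hard Lefschetz on $Z_s$.

The map $\beta$ is injective. To see this, take the cyclic cover $\tilde D\to D$ defined by a general section of $K_F^m|_D$. A nonzero section of $\mathcal R^{n-1}$ pulls back to a nonzero holomorphic $(n-2)$-form on the manifold $\tilde D$. Its product with $\omega$ is nonzero, by hard Lefschetz on $\tilde D$.

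If $j(\eta)=0$, then $\eta$ is the image of some $x\in H^0(\mathcal R^{n-1})$. If also $\eta\lrcorner\,\omega=0$, then $\beta(x)$ comes from $H^1(\mathcal E^n)$. So $x$ comes from $H^0(\mathcal E^{n-1})$, and $\eta=0$. This proves (1). Likewise $\alpha$ maps $H^0(T_F)$ isomorphically onto the image of $H^1(\mathcal O_F)$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:Torelli}]
The plurigenera are constant by Levine's theorem (\S\ref{sec:pluri}). By Theorem \ref{main:ring}, all fibers have the same canonical ring $R$. Choose $m\geq2$ such that $R_m$ generates $\bigoplus_kR_{km}$. Then $|mK_{X_y}|$ is free for every $y$, since some multiple of it is.

We use \S\ref{sec:Schwarz} with $S=Y$. Let $E^\sm\subset E$ be the Zariski open set of sections with smooth divisor. It maps onto $Y$, and we may assume $E^\circ\subset E^\sm$. The cohomology $H=H^*(Z_s,\bQ)$ is a VHS on all of $E^\sm$. Below, $\End H$ denotes the degree preserving endomorphisms.

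\smallskip
\emph{Step 1: $\pr\theta_ve=0$ on $E^\circ$, for all $v$.} We adapt Calabi's rigidity argument \cite{Cal53}. Fix $(y_0,s_0)\in E^\circ$, trivialize $E$ near $y_0$, and take $w$ as in Lemma \ref{lem:factor}. By Theorem \ref{main:Lip} and Lemma \ref{lem:delta}, $\Phi_y=\Phi_{y_0}\circ G_y$ with $G_y\in\GL_N(\bC)$. As $y\to y_0$, the $G_y$ stay in a compact set and accumulate only at isometries of $\Phi_{y_0}$. After composing with such isometries, we may assume $G_y\to1$.

For $y$ near $y_0$, consider the holomorphic maps $s\mapsto w(y,s)$ and $s\mapsto w(y_0,G_ys)$ near $s_0$. Their $Q_\bW$-squares agree up to a constant factor. Treating $s$ and $\bar s$ as independent, we see that the same holds for the products of any two values. The values of each map span $\bW$, and $Q_\bW$ is nondegenerate. Hence
\[
w(y,s)=T_y\,w(y_0,G_ys)
\]
for a linear map $T_y$ independent of $s$.

Fix finitely many loops generating $\pi_1(E^\circ_{y_0},s_0)$. For $y$ close to $y_0$, the identity can be continued along each of them. So $T_y$ commutes with the monodromy, and it is a scalar by Lemma \ref{lem:irr}. Thus $y\mapsto[w(y,s_0)]\in\bP(\bW)$ takes values in the germ of submanifold $\{[w(y_0,s)]:s\text{ near }s_0\}$. By Lemma \ref{lem:Hess} the tangent space of this germ is $F^n\bW/\bC w$. So $\theta w=0$, and \eqref{eq:factor} gives the claim.

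\smallskip
\emph{Step 2: the invariant part of the Higgs field.} Let $\Gamma$ be the image of $\pi_1(E^\circ_y)$ in $\pi_1(E^\sm)$, for $y\in Y^\circ$. It is normal, because $E^\circ\to Y^\circ$ is a fiber bundle and $\pi_1(E^\circ)\to\pi_1(E^\sm)$ is onto. By (H2) it acts semisimply on $\End H$.

Let $\cA=(\End H)^\Gamma$. Let $\Pi:\End H\to\cA$ be the projection along the nontrivial isotypic components. It is flat on $E^\sm$, it is a map of $\cA$-bimodules, and it preserves every sub-local system. It preserves Hodge types on $E^\circ$ by (H2), and hence on $E^\sm$ by continuity. In particular $\cA$ is a sub-VHS. We claim that
\begin{equation}\label{eq:inv}
\theta_ve=\Pi(\theta_{\tilde v})\,e\qquad\text{on }E^\sm .
\end{equation}

It suffices to check this on $E^\circ$. For $a\in\cA_\bC$ we have $[\theta_{\tilde v},a]\in\cA_\bC$, so $[\theta_{\tilde v},a]=[\Pi\theta_{\tilde v},a]$. Hence $\theta'=\theta_{\tilde v}-\Pi\theta_{\tilde v}$ commutes with $\cA_\bC$. Now $\pr$, extended by zero on the other eigenspaces and degrees, belongs to $\cA_\bC$. Therefore
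\[
\theta'e=\pr\theta'e=\pr\theta_ve-\pr\Pi(\theta_{\tilde v})\,e.
\]
The first term vanishes by Step 1. The operator $\pr\Pi(\theta_{\tilde v})|_{W_y}$ commutes with an irreducible monodromy and has type $(-1,1)$, so it vanishes too. This proves \eqref{eq:inv}.

\smallskip
\emph{Step 3: a polarized VHS on $Y$.} Let $\fs\subset\End H$ be given by Lemma \ref{lem:der} for $\cN=\pi^*H^2(X_y,\bQ)$, and put $\fk=\fs\cap\cA$. This is a VHS on $E^\sm$ with an integral structure, polarized by the trace form.

It descends to $Y$. Indeed, let $U\subset Y$ be a ball over which $E^\sm$ has a holomorphic section. We may choose the section to meet $E^\circ$, so it maps a dense Zariski open set $U'\subset U$ into $E^\circ$. The group $\pi_1(E^\circ|_{U'})$ surjects onto $\pi_1(E^\sm|_U)$. It is generated by loops in a fiber and loops in the section, and both act trivially on $\fk$. So $\fk$ is a trivial local system on $E^\sm|_U$. Its Hodge filtration is constant along the fibers over $Y^\circ$ by (H2), and along all fibers by continuity.

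Lemma \ref{lem:const} now gives $[\theta_{\tilde v},\fk]=0$ for every $\tilde v$.

\smallskip
\emph{Step 4: conclusion.} The inclusion $\ker\kappa\subset\ker d\mathcal P$ is clear. Conversely, suppose that $\theta_v$ kills $H^{2,0}(X_y)$. Recall that $\theta_v$ is a derivation of the cohomology ring. Let $\omega$ be a K\"ahler class and $\sigma=\overline{\theta_v\omega}\in H^{2,0}$. If $n\geq2$, then $\sigma\omega^{n-1}=0$ for reasons of type, and so
\[
0=\theta_v(\sigma\,\omega^{n-1})=(n-1)\,\sigma\bar\sigma\,\omega^{n-2}.
\]
Thus $\theta_v\omega=0$; this is automatic if $n=1$. K\"ahler classes span $H^{1,1}$, so $\theta_v$ kills $H^2(X_y,\bC)$.

Choose $s\in E_y^\sm$ and a lift $\tilde v$ of $v$. Then $\theta_{\tilde v}\in\fs^{-1,1}$, and so $a=\Pi(\theta_{\tilde v})\in\fk^{-1,1}$. By Step 3, $[a,\bar a]=\Pi[\theta_{\tilde v},\bar a]=0$. Lemma \ref{lem:der} gives $a=0$. By \eqref{eq:inv} and \eqref{eq:VZ} we get $j(\kappa(v))=0$. Since also $\kappa(v)\lrcorner\,\omega=0$, Lemma \ref{lem:inj}(1) gives $\kappa(v)=0$.
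\end{proof}

\begin{proof}[Proof of Theorem \ref{main:iso}]
A holomorphic fiber bundle has locally constant periods. Conversely, suppose $d\mathcal P=0$. Then $\kappa=0$ by Theorem \ref{main:Torelli}. The function $h^0(X_y,T_{X_y})$ is upper semicontinuous. By Lemma \ref{lem:inj}(2), applied along a local section of $E^\sm$, it is also lower semicontinuous. So
\[
h^0(X_y,T_X|_{X_y})=h^0(X_y,T_{X_y})+\dim Y
\]
is constant. By Grauert's theorem $f_*T_X\to T_Y$ is onto. The flows of holomorphic lifts of coordinate vector fields trivialize $f$ locally.

In case (1), the given class defines a flat real polarization of $R^2f_*\bZ$. So $d\mathcal P=0$ by Lemma \ref{lem:const}.

In case (2), let $\cN\subset R^2f_*\bQ$ be the local system of classes all of whose parallel transports have type $(1,1)$. On the universal cover of $Y$, the locus where a given rational class has type $(1,1)$ is analytic. By Baire's theorem, for a dense set of $y$ the space $\cN_y$ contains every rational $(1,1)$-class, and in particular an ample one.

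The degree preserving derivations of $H^*(X_y,\bQ)$ killing $\cN_y$ form a VHS $\fs$ on $Y$ with an integral structure. By Lemma \ref{lem:der}, the trace form polarizes it at the points just described. This form is flat, hence nondegenerate everywhere, so its signs on the Hodge components are constant. Thus it is a polarization on all of $Y$, and $[\theta_v,\fs]=0$ by Lemma \ref{lem:const}. Since $\theta_v\in\fs^{-1,1}$, Lemma \ref{lem:der} gives $\theta_v=0$ on a dense set. Hence $d\mathcal P=0$.
\end{proof}

\end{document}
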